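\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathscr F}
\newcommand{\E}{\mathscr E}
\newcommand{\LL}{\mathscr L}
\newcommand{\PP}{\mathbb P}

\title{Finite-time pinch-off for two-dimensional capillary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth solutions of the two-dimensional water wave system with surface tension whose depth vanishes in finite time. For every integer $k\ge4$, there is a smooth periodic initial state of positive depth whose free surface reaches the flat bottom at a time $T<\infty$, with
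\[
\min_x h(t,x)=(T-t)^k\bigl(1+o(1)\bigr),\qquad \|\nabla u(t)\|_{L^\infty}\asymp (T-t)^{-1}.
\]
The velocity and the curvature stay bounded, and the neck has a parabolic profile of width $(T-t)^{k/2}$. Without gravity, reflection gives an unforced sheet of ideal fluid that pinches off in finite time.
\end{abstract}

\tableofcontents

\section{Introduction}
A basic question about free-surface flows is whether a smooth motion can change the topology of the fluid. In a \emph{splash}, two parts of the fluid meet across the surrounding vacuum. In a \emph{pinch-off}, a neck of fluid thins to zero. Pinch-off is how jets and sheets break into drops, and it has a large experimental, numerical and asymptotic literature; see Eggers~\cite{Eggers}. For an incompressible fluid it requires the velocity gradient to become unbounded, because a Lipschitz flow cannot bring distinct particles together.

We study this question for an ideal irrotational fluid in
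\[
\Omega(t)=\{(x,y)\in\T\times\R:\ 0<y<h(t,x)\},\qquad \T=\R/2\pi\mathbb Z.
\]
The velocity is $u=\nabla\phi$, where $\Delta\phi=0$ and $\phi_y|_{y=0}=0$. Put $\psi=\phi|_{y=h}$ and $G[h]\psi=(\phi_y-h_x\phi_x)|_{y=h}$. With gravity $g\ge0$ and unit surface tension, the Euler equations take the Zakharov--Craig--Sulem form
\begin{equation}\label{WW}
\left\{\begin{aligned}
&h_t=G[h]\psi,\\
&\psi_t+\frac12\psi_x^2-\frac{(G[h]\psi+h_x\psi_x)^2}{2(1+h_x^2)}+gh=\kappa(h),
\qquad \kappa(h):=\partial_x\frac{h_x}{\sqrt{1+h_x^2}}.
\end{aligned}\right.
\end{equation}
The local theory of \eqref{WW} requires $\min h>0$; see \cite{Schweizer,ABZ,LannesBook}. The problem is whether this condition can fail in finite time. For $g=0$, reflection in the bottom turns this into the pinch-off problem for a symmetric liquid sheet.

Splash singularities were constructed by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano, without and with surface tension \cite{CCFGG1,CCFGG2}, and in three dimensions by Coutand--Shkoller~\cite{CS1}. A recent viscous example is due to Giga--Gu~\cite{GigaGu}. These solutions remain regular inside the fluid. When the closing gap contains fluid, Fefferman--Ionescu--Lie~\cite{FIL} and Coutand--Shkoller~\cite{CS2} exclude contact as long as the interface and the other fluid remain smooth. Coutand~\cite{Coutand} proved finite-time breakdown for a class of two-fluid vortex sheets, without identifying the singularity. Collision of a \emph{rigid} body with a wall in an ideal fluid was established in \cite{MR,Coutand}. For the one-fluid potential flow, Liu--Pego~\cite{LiuPego} discuss the open problem of producing a local singularity from smooth data. The evidence for capillary pinch-off is numerical and formal; see Day--Hinch--Lister~\cite{DHL} for axisymmetric flow, and Pugh--Shelley~\cite{PS} and Burton--Taborek~\cite{BT} for planar jets and sheets. Rigorous results for parabolic lubrication models include \cite{CENV,TF}. To our knowledge, no smooth solution of \eqref{WW} was previously known to lose positivity of the depth.

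\begin{theorem}[A countable family of touchdown laws]\label{main}
Let $g\ge0$, and let $k\ge4$ be an integer. There exist $T>0$ and a solution $(h,\psi)\in C^\infty([0,T)\times\T)$ of \eqref{WW}, even in $x$ and with $h>0$, such that, with $\tau=T-t$ and $Q(X)=1+X^2$,
\begin{equation}\label{profile}
h(t,x)=\tau^k\,Q\Bigl(\frac{x}{\tau^{k/2}}\Bigr)\Bigl(1+O\bigl((\tau+|x|)^{1/8}\bigr)\Bigr),\qquad |x|\le\pi.
\end{equation}
As $t\uparrow T$, the surface converges in $C^2(\T)$ to a profile that vanishes exactly at $x=0$. The velocity is uniformly bounded, while
\begin{equation}\label{rates}
\frac{k+o(1)}{\tau}\le\|\nabla u(t)\|_{L^\infty(\Omega(t))}\le\frac C\tau,
\qquad \partial_x^2\kappa(h)(t,0)=\frac{k(k+1)+o(1)}{\tau^2}.
\end{equation}
\end{theorem}

For $g=0$, the even extension of $\phi$ to $\{|y|<h\}$ satisfies the kinematic and dynamic conditions on both surfaces. This gives the following consequence.

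\begin{corollary}[Pinch-off of an ideal sheet]
The two-dimensional free-boundary Euler equations with surface tension, with no walls and no external force, have smooth periodic irrotational solutions whose fluid domain is connected for $t<T$ and pinches off at $t=T$.
\end{corollary}

\paragraph{Relation to boundary-layer separation.}
The mechanism comes from the work of Duong, Ghoul, Iyer and Maekawa~\cite{DGIM} on the stationary Prandtl system. They regularize a singular steady state by a rescaled ground state. The scale is dictated by one higher mode of the limiting linearized operator, expanded in iterated kernel elements, and each mode yields a separation law. This scheme has its origins in type~II parabolic blow-up \cite{HV,RS}. Here the singular state is a static meniscus tangent to the bottom, the ground states are the necks $x^2+\lambda^2$, and the $k$th mode imposes $\lambda^2=\tau^k$.

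\paragraph{Novelties.}
System \eqref{WW} is nonlocal and dispersive, so the comparison principles and spectral damping used in \cite{DGIM} are unavailable. We construct an approximate solution of infinite order and integrate away from the singular time, following a strategy of Merle~\cite{Merle}, Bourgain--Wang~\cite{BW} and Krieger--Schlag--Tataru~\cite{KST}. Three ingredients make this possible in a collapsing domain. The first is a right inverse of the limiting operator that produces no fast oscillations (Lemma~\ref{model}). The second is an energy corrected along the ground-state family, which limits the linearized growth rate to $C/\tau$ (Section~\ref{sec-energy}). The third is a regularity estimate whose leading coefficient depends only on $\|\nabla u\|_\infty$, with the depth entering polynomially through lower-order terms (Section~\ref{sec-high}).

\begin{remark}[Scope]
We do not claim that these solutions are stable, and their rates differ from the self-similar rate computed in \cite{BT}. The formal analysis also allows $k=3$, which is not treated here. Surface tension is essential to the construction.
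\end{remark}

\subsection*{Notation}
System \eqref{WW} is invariant under $(h,\psi)(t)\mapsto(h,-\psi)(T-t)$. \emph{From now on the singular time is $t=0$}, and $0<t\le t_0\le1/4$. Constants may depend on $k$ and $g$.

\paragraph{Unknowns and norms.}
We put $w=\psi_x$ and $U=(h,w)$, and write \eqref{WW} as $\partial_tU=\F(U)$. The function $w$ always has zero mean, and $\psi$ is recovered by adding a function of $t$ to a primitive of $w$. Set
\[
\|U\|_s=\|h\|_{H^s}+\|w\|_{H^{s-3/2}}.
\]

\paragraph{Scales and weighted classes.}
For $|x|\le\pi$, let
\[
\lambda=t^{k/2},\qquad r=t+|x|,\qquad \rho=\lambda+|x|,\qquad\text{so that}\quad r^{k/2}\lesssim\rho\le r.
\]
A smooth function on $(0,t_0]\times\T$ belongs to $S^{\nu,a}$ if
\begin{equation}\label{class}
|\partial_t^i\partial_x^jf|\lesssim_{i,j}r^{\nu-a-i}\rho^{a-j}\qquad\text{for all }i,j\ge0.
\end{equation}
If $f$ also depends on $Y\in[-1,1]$, we require \eqref{class} for all its $Y$-derivatives. Indices add under multiplication. The derivative $\partial_t$ lowers $(\nu,a)$ by $(1,0)$, and $\partial_x$ lowers it by $(1,1)$. The classes decrease in each index, and
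\begin{equation}\label{trade}
S^{\nu,a}\subset S^{\nu-c(k/2-1),\,a+c}\qquad(c\ge0).
\end{equation}
Hence $S^\infty=\bigcap_\nu S^{\nu,a}$ does not depend on $a$. It consists of the functions all of whose derivatives are $O(r^N)$ for every $N$. Errors are measured in
\[
\mathcal R^\nu=\{f\in S^{\nu-4,-3/2}:\ f\text{ is odd in }x\}.
\]

\paragraph{Cutoffs.}
Fix an even $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. The functions $\chi_\delta=\chi(\sqrt{t^2+x^2}/\delta)$, $0<\delta<t_0/2$, are bounded in $S^{0,0}$, and $(1-\chi_\delta)S^{\nu,a}\subset S^\infty$.

\section{Formal derivation of the pinch-off dynamics}
\subsection{The flux formulation}
Fix an even $H\in C^\infty(\T)$, positive for $x\ne0$, that solves
\[
\kappa(H)-gH=2\quad\text{near }x=0,\qquad H(0)=H'(0)=0.
\]
Thus $H=x^2+O(x^4)$ is a static meniscus near the origin.

For $h>0$ even and $q$ odd, let $\Psi$ be harmonic in $\Omega$, with $\Psi=0$ on the bottom and $\Psi=q$ on the surface. Define
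\[
M[h]q=(\Psi_y-h_x\Psi_x)|_{y=h}.
\]
The velocity $u=(\Psi_y,-\Psi_x)$ has flux $q$, and its potential satisfies
\begin{equation}\label{flux}
\psi_x=M[h]q,\qquad G[h]\psi=-q_x.
\end{equation}
For an odd function $Z(t,x)$, put $h=H+Z_x$, $v=M[h]Z_t$ and $U=(h,-v)$. By \eqref{flux}, we have the exact identity
\begin{equation}\label{residual}
\partial_tU-\F(U)=(0,-\E(Z)),
\end{equation}
where
\begin{equation}\label{defE}
\E(Z)=v_t-\partial_x\mathcal B+\partial_x\bigl(\kappa(h)-gh\bigr),
\qquad \mathcal B=\frac{v^2-Z_{tx}^2+2h_xZ_{tx}v}{2(1+h_x^2)}.
\end{equation}

\subsection{The linearized problem}
In a slender layer $M[h]q\approx q/h$. The linearizations of $\E$ at the singular state and at a regularized neck are therefore modeled by
\[
\LL_0=x^{-2}\partial_t^2+\partial_x^4,\qquad
\LL=h_0^{-1}\partial_t^2+\partial_x^4,\qquad h_0:=H+t^k.
\]
On $x>0$, let $A=x^2\partial_x^4$. Its kernel elements with $Z(0)=Z_{xx}(0)=0$ are spanned by $x$ and $x^3$. Define a right inverse by
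\[
A^{-1}x=\tfrac16x^3\log x,\qquad
A^{-1}f=\frac16\int_0^x(x-x')^3\frac{f(x')}{x'^2}\,dx'\quad\text{if }f=O(x^a),\ a>1.
\]
The iterates $A^{-m}x$ have the form $x^{2m+1}(c_m\log x+c_m')$, and $A^{-m}x^3$ is a multiple of $x^{2m+3}$. The finite sums
\begin{equation}\label{modes}
P_i=\sum_{m\ge0}\bigl((-\partial_t^2)^mt^i\bigr)A^{-m}x,\qquad
\widetilde P_i=\sum_{m\ge0}\bigl((-\partial_t^2)^mt^i\bigr)A^{-m}x^3
\end{equation}
are annihilated by $\LL_0$. Up to logarithms, they are homogeneous of degrees $i+1$ and $i+3$.

Since $\partial_xP_k(t,0)=t^k$, the choice $Z=P_k$ matches the neck $x^2+\lambda^2$ with $\lambda^2=t^k$. For $k>2$, the neck is much narrower than the self-similar scale $x\sim t$, and $\partial_xP_k\ll x^2$ when $\lambda\ll x\ll1$. This predicts \eqref{profile}.

\section{Strategy of the proof}
\paragraph{The approximate solution.}
Starting from $P_k$, we remove the error in three regions. In the neck we invert $\partial_x^4$, and at the scale $x\sim t$ we invert $\LL_0$. Each such pair of steps gains a factor $r^{1/4}$. Once the error lies in $S^\infty$, repeated integration in time makes it $O(t^N)$ for every $N$. This occupies Sections~\ref{sec-ell}--\ref{sec-app}.

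\paragraph{The exact solution.}
We solve \eqref{WW} from the times $\epsilon_j=2^{-j}T$, with the approximate solution as datum. Consecutive solutions differ by $O(\epsilon_j^N)$ in a low norm, since linear perturbations grow only polynomially. Their high norms are bounded by fixed powers of $\epsilon_j^{-1}$. Interpolation, as in the Bona--Smith argument~\cite{BS}, then gives convergence in $C^\infty$. Section~\ref{sec-exist} carries this out, and Sections~\ref{sec-energy}--\ref{sec-high} prove the two estimates.

\section{Existence of a solution in the pinch-off regime}\label{sec-exist}
\subsection{Local theory}
We use the classical local theory in the following form; see \cite{Schweizer,ABZ} and \cite[Chapter~9]{LannesBook}. The proofs on $\R$ apply equally on $\T$.

\begin{theorem}[Local existence]\label{LWP}
Every smooth datum with $\min h>0$ generates a unique maximal smooth solution of \eqref{WW}. The solution continues past any finite time up to which $1/\min h$ and all the norms $\|U\|_s$ stay bounded.
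\end{theorem}

By uniqueness, evenness of $(h,\psi)$ is preserved. We also need crude bounds with controlled dependence on the depth.

\begin{lemma}[Polynomial bounds]\label{poly}
Let $s\ge1$ be an integer. Consider $\F(U)$ in the norm $\|\cdot\|_s$, the velocity $u(x,h(x)Y)$ in $H^{s+1}(\T\times(0,1))$, and $M[h]q$ in $H^s$. On $\{\min h>0\}$, these are $C^2$ functions of $(U,q)$ for the norm $\|U\|_{s+4}+\|q\|_{H^{s+4}}$. They and their first two differentials are bounded by a polynomial in this norm and $1/\min h$.
\end{lemma}
\begin{proof}
Reflect in the bottom and put $y=hY$. Both $\phi$ and $\Psi$ then solve Dirichlet problems on $\T\times(-1,1)$ for
\[
\operatorname{div}(\mathsf A\nabla\Phi)=0,\qquad
\mathsf A=\begin{pmatrix}h&-h_xY\\-h_xY&(1+h_x^2Y^2)/h\end{pmatrix}.
\]
Since $\det\mathsf A=1$, the ellipticity constant and the $C^{s+1}$ norm of $\mathsf A$ are polynomially bounded. Apply the energy estimate to $\partial_x^j\Phi$ for $j\le s+1$, and recover the $Y$-derivatives from the equation. This bounds $\nabla\Phi$ in $H^{s+1}$ in finitely many steps, each costing a polynomial factor. The differentials of $\Phi$ solve the same equation with sources in divergence form. Taking traces completes the proof.
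\end{proof}

\subsection{The approximate solution and a priori estimates}
\begin{proposition}[Approximate solution]\label{app}
For $t_0$ small, there is an odd $Z$ such that
\begin{equation}\label{Zclass}
Z\in S^{k/2+2,\,2},\qquad Z-t^kx\chi(x)\in S^{25/8,\,3},\qquad H+Z_x\gtrsim\rho^2,
\end{equation}
and $\|\E(Z)(t)\|_{H^s}\lesssim_{s,N}t^N$ for all $s$ and $N$.
\end{proposition}

Let $U^a=(h^a,-M[h^a]Z_t)$, where $h^a=H+Z_x$. Lemma~\ref{poly} gives $\|U^a(t)\|_s\le t^{-C_s}$. For $0<\epsilon\le t_0$, let $U^\epsilon$ equal $U^a$ on $(0,\epsilon]$, and let it be the maximal solution with datum $U^a(\epsilon)$ for $t\ge\epsilon$.

\begin{definition}
Given $n$, we say that $U^\epsilon$ is \emph{trapped} on $(0,\bar t\,]\subset(0,t_0]$ if it exists there and satisfies $\|U^\epsilon(t)-U^a(t)\|_{15}\le t^n$.
\end{definition}

There is $n_0$ such that the next two propositions hold for $n\ge n_0$. Their constants do not depend on $n$, $\epsilon$, $\epsilon'$ or $\bar t$.

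\begin{proposition}[Linearized estimate]\label{lin}
Let $U^\epsilon$ be trapped on $(0,\bar t\,]$, and let $0<\epsilon'<\bar t$. Suppose that $\dot U$ is smooth in $x$, continuous and piecewise smooth in $t$, and solves
\[
\partial_t\dot U=d\F(U^\epsilon)\dot U+f,\qquad \dot U(\epsilon')=0.
\]
Then $\|\dot U(t)\|_1\le(\epsilon')^{-C}\int_{\epsilon'}^t\|f\|_3$ for $\epsilon'\le t\le\bar t$.
\end{proposition}

\begin{proposition}[Higher regularity]\label{high}
If $U^\epsilon$ is trapped on $(0,\bar t\,]$, then $\|U^\epsilon(t)\|_s\le\epsilon^{-C_s}$ for every $s$ and for $\epsilon/2\le t\le\bar t$.
\end{proposition}

\subsection{Completion of the construction and proof of Theorem~\ref{main}}
\emph{The bootstrap.} We choose $n\ge n_0$ large and then $T\le t_0$ small. Put $\epsilon_j=2^{-j}T$ and $U_j=U^{\epsilon_j}$, so that $U_0=U^a$ on $(0,T]$. We claim that every $U_j$ exists on $(0,T]$ and that
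\begin{equation}\label{boot}
\|U_j-U_{j-1}\|_{15}\le\epsilon_j^{n+1}\qquad(j\ge1).
\end{equation}
The difference vanishes for $t\le\epsilon_j$, and $\sum_{\epsilon_i\le t}\epsilon_i^{n+1}\le t^n$. Thus \eqref{boot} for all indices up to $j$ implies that $U_j$ is trapped.

Assume the claim for smaller indices, and suppose that \eqref{boot} holds on $(0,\bar t\,]$. On $[\epsilon_j,\bar t\,]$, the difference $\dot U=U_j-U_{j-1}$ solves the equation linearized at $U_{j-1}$. Its source $f$ consists of a quadratic Taylor remainder and the term $\mathbf 1_{\{t<2\epsilon_j\}}(0,\E(Z))$. Lemma~\ref{poly}, interpolation and \eqref{boot} give
\[
\|f\|_3\le\epsilon_j^{-C}\|\dot U\|_7^2+C_N\epsilon_j^N,\qquad
\|\dot U\|_7^2\lesssim\|\dot U\|_1\|\dot U\|_{13}\le\epsilon_j^{n+1}\|\dot U\|_1.
\]
By Proposition~\ref{lin},
\[
\sup\|\dot U\|_1\le\epsilon_j^{n-C'}\sup\|\dot U\|_1+C_N\epsilon_j^{N-C'},
\]
with $C'$ independent of $n$ and $N$. Fix $n\ge C'+1$ and absorb the first term. Interpolating with Proposition~\ref{high}, we obtain
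\begin{equation}\label{fast}
\sup_{(0,\bar t\,]}\|U_j-U_{j-1}\|_s\le C_{s,N}\,\epsilon_j^N\qquad\text{for all }s,N,
\end{equation}
with constants independent of $j$, $\bar t$ and $T$. If $C_{15,n+2}T\le1/2$, this improves \eqref{boot} by a factor of two. Trapping keeps the depth bounded below on $[\epsilon_j,\bar t\,]$, and Proposition~\ref{high} bounds every norm. Theorem~\ref{LWP} and continuity therefore extend \eqref{boot} to $(0,T]$, which proves the claim.

By \eqref{fast}, $U_j$ converges to a smooth solution $U$ on $(0,T]$. Using the equation for the time derivative, we get
\begin{equation}\label{close}
\|U-U^a\|_s+\|\partial_t(U-U^a)\|_s\lesssim_{s,N}t^N\qquad\text{for all }s,N.
\end{equation}

\emph{Asymptotics at the singular time.} By \eqref{Zclass}, $h^a-h_0\in S^{17/8,2}$. This proves \eqref{profile} and gives $h_{xx}=H''+O(r^{1/8})$. Away from $x=0$, all derivatives of $h^a$ are bounded. Hence $h(t)$ converges in $C^2$ as $t\downarrow0$, and its limit is comparable to $x^2$.

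The upper bounds for $u$ and $\nabla u$ pass to the limit from Lemma~\ref{coef} below. At $x=0$, the vertical velocity equals $h_t$ on the surface and $0$ on the bottom. Consequently $\|\nabla u\|_\infty\ge|h_t/h|(t,0)=(k+o(1))/t$.

Finally, for the approximate solution, Lemma~\ref{ell} below gives
\[
v-kt^{k-1}x\chi(x)/h_0\in S^{1/8,1},\qquad \mathcal B-\tfrac12v^2\in S^{2,4}.
\]
Differentiating \eqref{defE} at $x=0$, where $v=0$, we find
\[
\partial_x^2\kappa(h^a)=-v_{tx}+v_x^2+O(1)=\bigl(k+k^2+o(1)\bigr)t^{-2}.
\]
Estimate \eqref{close} and time reversal complete the proof. \qed

\section{Elliptic estimates in the neck}\label{sec-ell}
Let $h\in S^{2,2}$ satisfy $h\ge c\rho^2$, so that $1/h\in S^{-2,-2}$. In the coordinates $(x,Y)=(x,y/h)$,
\[
h^2\Delta=\partial_Y^2+\mathcal K,\qquad \mathcal K=h^2\bigl(\partial_x-h^{-1}h_xY\partial_Y\bigr)^2,
\]
and $\mathcal K$ maps $S^{\nu,a}$ to $S^{\nu+2,a+2}$.

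\begin{lemma}\label{ell}
\textup{(i)} If $f,f_\pm\in S^{\nu,a}$, then the solution of $(\partial_Y^2+\mathcal K)\Phi=f$ with $\Phi|_{Y=\pm1}=f_\pm$ belongs to $S^{\nu,a}$.

\textup{(ii)} If $q\in S^{\nu,a}$, then $M[h]q-q/h$ and $G[h]q$ belong to $S^{\nu,a}$. The derivatives of $M[h]q$ and $G[h]q$ with respect to $h$, in a direction $\dot h\in S^{\nu',a'}$, belong to $S^{\nu+\nu'-4,\,a+a'-4}$.

For fixed $c$, the bounds are uniform on bounded subsets of these classes.
\end{lemma}
\begin{proof}
\emph{Proof of (i).} Solve the Dirichlet problem for $\partial_Y^2$ repeatedly, treating $\mathcal K$ as an error. After $N$ steps, the boundary data vanish and the source lies in $S^{\nu+2N,a+2N}$. We may therefore assume that $f_\pm=0$ and $|\partial_t^i\partial_x^j\partial_Y^lf|\lesssim\rho^{p-i-j}$, with $p\ge4$ as large as we wish.

Then $\Delta\Phi=f/h^2$ is bounded, and the barrier $C(\|h\|_\infty^2-y^2)$ shows that $\Phi$ is bounded. With $\tilde\rho=(\lambda^2+x^2)^{1/2}$, we have
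\[
(\partial_Y^2+\mathcal K)\bigl(\tilde\rho^{\,p}(2-Y^2)\bigr)=-2\tilde\rho^{\,p}+O(\tilde\rho^{\,p+2})\le-\tilde\rho^{\,p}
\]
on a region $\{\tilde\rho\le c_p\}$. The maximum principle there gives $|\Phi|\lesssim\rho^p$ everywhere.

After the substitution $x=x_0+h(t,x_0)X$, the operator is uniformly elliptic with uniformly smooth coefficients for $|X|\le c'$. Schauder estimates give $|\partial_x^j\partial_Y^l\Phi|\lesssim\rho^{p-2j}$. The function $\Phi_t$ solves the same problem with source $f_t-[\partial_t,\mathcal K]\Phi$, and similarly for higher time derivatives. Thus each fixed derivative of $\Phi$ is $O(\rho^{p-C})$, with $C$ independent of $p$. This proves (i).

\emph{Proof of (ii).} Both operators are given by
\[
\bigl(h^{-1}(1+h_x^2)\Phi_Y-h_x\Phi_x\bigr)\big|_{Y=1},
\]
with $f=0$, and with $f_\pm=\pm q$ for $M$ and $f_\pm=q$ for $G$. By (i), $\Phi$ differs from $qY$, respectively $q$, by an element of $S^{\nu+2,a+2}$. This gives the first assertion. The variation of $\Phi$ has zero boundary values and source $-\dot{\mathcal K}\Phi\in S^{\nu+\nu',a+a'}$. Applying (i) again gives the second.
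\end{proof}

\section{Analysis of the limiting operator}
For functions on $\{t>0,\ x>0\}$, define $S_0^{\nu,a}$ by \eqref{class} with $x$ in place of $\rho$. Set
\[
\mathcal W^\nu=\{W\in S_0^{\nu,1}:\ W_{xx}\in S_0^{\nu-2,\,3/4}\}.
\]
We solve dyadic pieces of the source \emph{toward} $t=0$. We then subtract Taylor polynomials, as in pointwise Schauder theory.

\begin{lemma}[Inverse of $\LL_0$]\label{model}
Let $\nu>4$ be a noninteger, and let $f\in S_0^{\nu-4,0}$ have bounded support. Then $\LL_0W=f$ has a solution $W\in\mathcal W^\nu$.
\end{lemma}
\begin{proof}
A dyadic partition of unity in $r$ gives
\[
f=\sum_\delta\delta^{\nu-4}f_\delta(t/\delta,x/\delta).
\]
Here $f_\delta$ is supported in $1/2\le r\le2$, and each $\partial_t^i(x\partial_x)^jf_\delta$ is bounded uniformly in $\delta$. All bounds below share this uniformity.

\emph{A single piece.} Realize $A$ as the nonnegative self-adjoint operator on $L^2(x^{-2}dx)$ associated with the closed form $\int W_{xx}^2$, with its maximal domain. Elements of this domain lie in $H^2(0,1)$ and vanish at $0$. Let $W=W_\delta$ solve $W_{tt}+AW=x^2f_\delta$, with $W=0$ for $t\ge2$. By Duhamel's formula, every $\partial_t^iW$ is bounded in the form domain for $0\le t\le2$.

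For $x\le2$, it follows that $\partial_t^iW=O(x)$, so $W_{xxxx}=f_\delta-x^{-2}W_{tt}=O(x^{-1})$. Testing the equation with $x\chi(x)$ gives $W_{xx}(t,0)=0$. Hence $W_{xx}=O(x^{3/4})$. Differentiating the equation shows that these bounds persist under $\partial_t$ and $x\partial_x$.

For large $x$, put $e[W]=x^{-2}W_t^2+W_{xx}^2$ and $N_p[W]=\sup_t\int(1+x)^pe[W]$. Let $\omega$ be a truncated weight that equals $1$ on $[0,2]$, is constant near infinity, and satisfies $|\omega^{(j)}|\lesssim(1+x)^{p-j}$ for $j\le2$. Then
\[
\frac d{dt}\int\omega\,e[W]=2\int f_\delta W_t-2\int W_{xx}(2\omega'W_{tx}+\omega''W_t).
\]
Interpolation on intervals of length $\sqrt x$ gives
\[
\int_2^\infty x^{p-3/2}W_{tx}^2\lesssim\int_2^\infty x^{p-1/2}\bigl(W_{txx}^2+x^{-2}W_t^2\bigr).
\]
Applying Cauchy--Schwarz and removing the truncation, we obtain
\[
N_p[W]\lesssim1+N_{p-1/2}[W]+N_{p-1/2}[W_t].
\]
The same inequality holds for all time derivatives of $W$. By induction, every $N_p[\partial_t^iW]$ is bounded. Integration in time and the equation now show that $W$ and all its derivatives decay faster than any power of $x$.

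\emph{Expansion at the corner.} For $t,x\le1/4$, the source vanishes. There $W+A^{-1}W_{tt}$ is a cubic polynomial in $x$ whose value and second derivative vanish at $0$. It therefore equals $b(t)x+c(t)x^3$, where $b$ and $c$ have bounded derivatives of every order. Iterating this identity gives
\begin{equation}\label{corner}
W=\sum_{m<J}(-1)^m\bigl(b^{(2m)}A^{-m}x+c^{(2m)}A^{-m}x^3\bigr)+O(x^{2J}).
\end{equation}
The remainder bound persists under $\partial_t$ and $x\partial_x$. With the modes \eqref{modes}, set
\[
\Pi_\delta=\sum_{i+1<\nu}\frac{b^{(i)}(0)}{i!}P_i+\sum_{i+3<\nu}\frac{c^{(i)}(0)}{i!}\widetilde P_i.
\]
Choose $\nu_-<\nu<\nu_+$ such that $[\nu_-,\nu_+]$ contains no integer. Apply Taylor's formula to $b$ and $c$ in \eqref{corner}, with $J$ large. It shows that $W_\delta-\Pi_\delta$ satisfies the bounds of $\mathcal W^{\nu_+}$ for $r\le1$. Indeed, the remaining terms have degree at least $\lceil\nu\rceil>\nu_+$, and each logarithm is accompanied by at least $x^3$.

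For $r\ge1$, the same function satisfies the bounds of $\mathcal W^{\nu_-}$. This follows from the decay of $W_\delta$ and the degrees of the terms in $\Pi_\delta$. Finally,
\[
\sum_\delta\delta^\nu\min\{(r/\delta)^{\nu_+},(r/\delta)^{\nu_-}\}\lesssim r^\nu.
\]
Hence $\sum_\delta\delta^\nu(W_\delta-\Pi_\delta)(t/\delta,x/\delta)$ belongs to $\mathcal W^\nu$. It solves the equation because $\LL_0\Pi_\delta=0$.
\end{proof}

For $W\in\mathcal W^\nu$, let $\widehat W$ be the odd extension in $x$ of
\[
W-\chi(x/\lambda)\bigl(W-xW_x(t,0)\bigr).
\]
It is linear in $x$ for $|x|\le\lambda$, and hence smooth.

\begin{lemma}[Matching with the neck]\label{match}
\textup{(i)} Let $f\in S^{\nu-4,0}$ be odd. Suppose that, near $r=0$, we have $W\in\mathcal W^\nu$ and $\LL_0W=f$ for $x>0$. Then, for small $\delta$,
\[
\chi_\delta\widehat W\in S^{\nu,1},\qquad \LL(\chi_\delta\widehat W)-f\in\mathcal R^{\nu+1/4}.
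\]

\textup{(ii)} Let $\nu>4$ be a noninteger. For every $f\in\mathcal R^\nu$, there is an odd $W\in S^{\nu,1}$ with $\LL W-f\in\mathcal R^{\nu+1/4}$.
\end{lemma}
\begin{proof}
\emph{Proof of (i).} Terms supported away from $r=0$ lie in $S^\infty$. For $x\le2\lambda$, the function $W-xW_x(t,0)=\int_0^x(x-x')W_{xx}\,dx'$ satisfies the bounds of $S_0^{\nu,11/4}$. On $|x|\le2\lambda$, we therefore have $\widehat W\in S^{\nu,1}$ and $\LL\widehat W-f\in S^{\nu-4,-5/4}$. Since $\rho/r\lesssim\lambda/t\le r$ there, the last bound implies that of $\mathcal R^{\nu+1/4}$.

For $x\ge2\lambda$, we have $\rho\asymp x$ and
\[
\LL\widehat W-f=-\frac{h_0-x^2}{h_0x^2}W_{tt}.
\]
By \eqref{trade}, $t^k\in S^{k,0}\subset S^{5/2,3/2}$. Thus $h_0-x^2\in S^{5/2,3/2}$ near the origin, and the error satisfies the bounds of $\mathcal R^{\nu+1/2}$.

\emph{Proof of (ii).} Let $I$ be the odd function with $I_x(t,0)=0$ and
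\[
I_{xxx}(t,x)=-\int_x^\pi\chi\bigl(x'/(2t)\bigr)f(t,x')\,dx'.
\]
On $|x|\le2t$, we have $I_{xxxx}=f$, $I_{xxx}\in S^{\nu-3,-1/2}$ and $I\in S^{\nu,5/2}$. Put $W_1=\chi(x/t)I$. Then $W_1\in S^{\nu,5/2}$, and
\[
f-\LL W_1=(f-\partial_x^4W_1)-h_0^{-1}\partial_t^2W_1\in S^{\nu-4,0},
\]
since the first term is supported where $\rho\asymp r$. Cut this remainder off near $r=0$ and restrict it to $x>0$. Lemma~\ref{model} and part (i) then apply.
\end{proof}

\section{Construction of the approximate solution}\label{sec-app}
Call an odd $Z$ \emph{admissible} if $Z\in S^{k/2+2,2}$ and $h=H+Z_x\gtrsim\rho^2$. By \eqref{trade} and $k\ge4$, this implies
\begin{equation}\label{adm}
Z\in S^{3,3}\cap S^{7/2,5/2},\qquad h\in S^{2,2}.
\end{equation}

\begin{lemma}[Nonlinear terms]\label{nonlin}
Let $Z$ be admissible, and let $W\in S^{\nu,1}$ be odd. Then $d\E(Z)W-\LL W\in\mathcal R^{\nu+1/2}$. If $Z\in S^{\nu,1}$, then also $\E(Z)-\LL Z\in\mathcal R^{\nu+1/2}$.
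\end{lemma}
\begin{proof}
All terms are odd, and we must place them in $S^{\nu-7/2,-3/2}$.

\emph{Inertia.} By \eqref{adm}, $h-h_0\in S^{5/2,3/2}$ and $h_t\in S^{3/2,3/2}$. Therefore
\[
\partial_t(W_t/h)-W_{tt}/h_0=\frac{h_0-h}{hh_0}W_{tt}-\frac{h_t}{h^2}W_t\in S^{\nu-7/2,-3/2}.
\]
The variation of $v$ is $\dot v=M[h]W_t+dM[h](W_x)Z_t$. By Lemma~\ref{ell} and \eqref{adm},
\[
M[h]W_t-W_t/h\in S^{\nu-1,1},\qquad
dM[h](W_x)Z_t\in S^{\nu-5/2,-3/2}\cap S^{\nu-3,-1}.
\]
Thus $\dot v_t-W_{tt}/h_0$ has the required bound.

\emph{The quadratic term.} We have $v,Z_{tx}\in S^{1/2,1/2}$ and $\dot v,W_{tx}\in S^{\nu-3,-1}$. Moreover, $h_x\in S^{1,1}$, and its variation $W_{xx}$ lies in $S^{\nu-2,-1}$. The variation of $\mathcal B$ therefore lies in $S^{\nu-5/2,-1/2}$, and its $x$-derivative is acceptable.

\emph{Capillarity and gravity.} Since $(1+h_x^2)^{-3/2}-1\in S^{2,2}$,
\[
\partial_x^2\bigl((1+h_x^2)^{-3/2}W_{xx}\bigr)-gW_{xx}-W_{xxxx}\in S^{\nu-2,-1}.
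\]
This proves the first assertion.

For the second, use the same bounds with $W=Z$, noting that now $v,Z_{tx}\in S^{\nu-3,-1}$. The difference $\kappa(h)-\kappa(H)$ is the integral of the curvature variations along $H+\mu Z_x$, $0\le\mu\le1$. The remaining term $\partial_x(\kappa(H)-gH)$ vanishes near $x=0$ and belongs to $S^\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{app}]
\emph{The leading mode.} Set
\[
Z_0=t^kx\chi(x)+\chi_\delta(\widehat P_k-t^kx).
\]
The first term lies in $S^{k+1,1}\subset S^{k/2+2,2}$. The second lies in $S^{k+1-\eta,3-\eta}$ for every $\eta>0$, and hence in $S^{k+1/2,3}$ by \eqref{trade}. Thus $Z_0$ is admissible for $t_0$ and $\delta$ small. Since $P_k\in\mathcal W^{k+7/8}$ near $r=0$, Lemmas~\ref{match}(i) and~\ref{nonlin} give $\E(Z_0)\in\mathcal R^{k+9/8}$.

\emph{Corrections at the corner.} The numbers $\nu_j=k+9/8+j/4$ are never integers. Suppose that $Z_j$ is admissible and $\E(Z_j)\in\mathcal R^{\nu_j}$. Lemma~\ref{match}(ii) gives an odd $W_j\in S^{\nu_j,1}$ with
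\[
\LL W_j+\E(Z_j)\in\mathcal R^{\nu_{j+1}}.
\]
This property survives multiplication of $W_j$ by any $\chi_{\delta_j}$. Choose $\delta_j$ so small that the seminorms of $W_j$ in $S^{\nu_j-1/8,1}$ involving at most $j+1$ derivatives are below $c_*2^{-j}$. Then $|\partial_xW_j|\lesssim c_*2^{-j}\rho^2$. For $c_*$ small, the lower bound on the depth is preserved throughout the iteration. Lemma~\ref{nonlin}, integrated along the segment from $Z_j$ to $Z_{j+1}=Z_j+W_j$, gives $\E(Z_{j+1})\in\mathcal R^{\nu_{j+1}}$.

The sum $Z_\infty=Z_0+\sum_jW_j$ satisfies $Z_\infty-Z_j\in S^{\nu_j,1}$ for every $j$. Another application of Lemma~\ref{nonlin} gives $\E(Z_\infty)\in S^\infty$. Since $S^{k+9/8,1}\subset S^{25/8,3}$, the function $Z_\infty$ satisfies \eqref{Zclass}.

\emph{Corrections in the outer region.} Let $U=(h,w)$ be associated with $Z_\infty$ as in \eqref{residual}. Then $w\in S^{0,1}$, and its primitive vanishing at $x=\pi$ lies in $S^{0,0}$. By Lemma~\ref{ell}, $d\F(U)$ maps $S^\infty$ to itself; for a variation $\dot w\in S^\infty$ we use the primitive $\int_0^x\dot w\in S^\infty$. By linearity, $d\F(U)$ also preserves $t^jS^\infty$. These facts remain true after adding small elements of $S^\infty$ to $U$.

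Suppose that $R=\partial_tU-\F(U)\in t^jS^\infty$, as holds initially with $j=0$. Add to $U$ the correction
\[
-\chi(t/\delta_j')\int_0^tR\,dt'\in t^{j+1}S^\infty.
\]
The new residual lies in $t^{j+1}S^\infty$. All residuals and corrections have zero mean and the parity of $U$. If $\delta_j'\to0$ fast enough, we can sum the corrections as above while keeping $h\gtrsim\rho^2$. The resulting residual $(R_1,R_2)$ belongs to $t^NS^\infty$ for every $N$.

Finally, put $Z=\int_0^x(h-H)$. Then $Z-Z_\infty\in S^\infty$, so \eqref{Zclass} holds. By \eqref{flux},
\[
w+M[h]Z_t=M[h]\int_0^xR_1\in t^NS^\infty\qquad\text{for every }N.
\]
Replacing $w$ by $-M[h]Z_t$ therefore preserves the residual bound, and \eqref{residual} completes the proof.
\end{proof}

\section{The modulated energy estimate}\label{sec-energy}
Let $U=U^\epsilon=(h,w)$ be trapped. Its kinematic equation $h_t=G[h]\psi$ is exact at all times. Write $G=G[h]$, and set
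\[
(V,B)=u|_{y=h},\qquad D_t=\partial_t+V\partial_x,\qquad
\mathfrak a=g+D_tB,\qquad \gamma=(1+h_x^2)^{-3/2}.
\]
Let $V^a$ be the horizontal surface velocity of $U^a$. We define an inner velocity and a corrector by
\[
V^\flat=\chi(x/t)V^a,\qquad \Xi_x=M[h]V^\flat.
\]
Since $V^\flat$ is odd, $\Xi$ is periodic, and \eqref{flux} gives $G\Xi=-V_x^\flat$.

\begin{lemma}[Coefficient bounds]\label{coef}
If $n_0$ is large enough, then $h\asymp\rho^2$ and
\begin{gather*}
|h_x|+|h_{xx}|+|h_{xt}|+|u|+|\mathfrak a|+\rho|\mathfrak a_x|\lesssim1,\\
|\nabla u|+|V|/\rho+|V_x|+\rho|V_{xx}|+|V^\flat_x|+|(V-V^\flat)_{xx}|\lesssim1/t,\\
|\Xi_x|+t|(D_t\Xi)_x|\lesssim\lambda/(t\rho^2).
\end{gather*}
\end{lemma}
\begin{proof}
First take $U=U^a$. By \eqref{adm} and Lemma~\ref{ell}, the stream function lies in $S^{2,3}\cap S^{k/2+1,2}$ in the variables $(t,x,Y)$. Hence
\[
u_1\in S^{0,1}\cap S^{k/2-1,0},\qquad u_2\in S^{1,2},\qquad \mathfrak a-g\in S^{0,2}.
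\]
The horizontal derivatives of $u$ are $O(1/r)$. They determine $\nabla u$, because the flow is incompressible and irrotational. The function $V-V^\flat$ is supported in $|x|\ge t$, where its second derivative is $O(r^{k/2-3})=O(1/t)$. Also $(t/\lambda)V^\flat\in S^{0,0}$, so $(t/\lambda)\Xi_x\in S^{-2,-2}$. Together with \eqref{adm}, these facts give all the bounds for $U^a$.

For a trapped $U$, Lemma~\ref{poly} and the equation give $\|\partial_t(U-U^a)\|_{11}\lesssim t^{n_0-C}$. By the same lemma, each listed quantity differs from its value at $U^a$ by $O(t^{n_0-C})$, where $C$ is independent of $n_0$. It suffices to take $n_0$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lin}]
Write $\dot U=(\zeta,\dot\psi_x)$ and $f=(f_1,\partial_xf_2)$. Potentials are understood modulo functions of $t$. Let $\|\varphi\|_G^2=\int\varphi\,G\varphi$ be the Dirichlet energy of the harmonic extension of $\varphi$. Comparison with the extension independent of $y$ gives
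\begin{equation}\label{dirichlet}
\|\varphi\|_G^2\le\int h\varphi_x^2.
\end{equation}

\emph{Modulation.} The coefficient $V_{xx}$ has size $1/(t\lambda)$ in the neck, which is too large for the usual energy estimate. We isolate the variation of the neck height:
\[
\bar\zeta(t)=\int\zeta\varrho\,dx,\qquad
\varrho=\frac{\chi(x/\lambda)}{\lambda\int\chi},\qquad \zeta^\circ=\zeta-\bar\zeta.
\]
We have $|\zeta(t,0)-\bar\zeta|\lesssim\sqrt\lambda\|\zeta_x\|_{L^2}$ and $\|1/\rho\|_{L^2}\lesssim\lambda^{-1/2}$. Hardy's inequality therefore gives
\begin{equation}\label{hardy}
\|\zeta^\circ/\rho\|_{L^2}\lesssim\|\zeta_x\|_{L^2}.
\end{equation}

Recall Lannes' shape derivative formula~\cite{Lannes},
\[
dG[h](\zeta)\psi=-G(B\zeta)-(V\zeta)_x.
\]
It shows that Alinhac's good unknown $\varphi_0=\dot\psi-B\zeta$ satisfies
\[
\zeta_t+(V\zeta)_x=G\varphi_0+f_1,\qquad
D_t\varphi_0=(\gamma\zeta_x)_x-\mathfrak a\zeta+f_2-Bf_1.
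\]
For the corrected unknown $\varphi=\varphi_0+\bar\zeta\,\Xi$, these equations become
\begin{align}
\zeta_t&=G\varphi-(V\zeta^\circ)_x-\bar\zeta\,(V-V^\flat)_x+f_1,\label{z-eq}\\
D_t\varphi&=(\gamma\zeta_x)_x-\mathfrak a\zeta+\bar\zeta'\,\Xi+\bar\zeta\,D_t\Xi+f_2-Bf_1.\label{p-eq}
\end{align}
Set $E=\|\varphi\|_G^2+\int(\gamma\zeta_x^2+\zeta^2)$, so that $\|\zeta\|_\infty\lesssim\sqrt E$.

By \eqref{dirichlet} and Lemma~\ref{coef},
\[
\|\varrho\|_G\lesssim\lambda^{-1/2},\qquad \|\varrho_t\|_{L^1}+\|V\varrho_x\|_{L^1}\lesssim t^{-1}.
\]
Test \eqref{z-eq} with $\varrho$. Since $k\ge4$ implies $t^{-1}\le\lambda^{-1/2}$, we obtain
\begin{equation}\label{mod}
|\bar\zeta'|\lesssim\lambda^{-1/2}\sqrt E+\|f\|_3.
\end{equation}
In the same way,
\begin{equation}\label{corr}
\|\Xi\|_G\lesssim\frac{\sqrt\lambda}{t},\qquad
\|D_t\Xi\|_G\lesssim\frac{\sqrt\lambda}{t^2}\le\frac1t,\qquad
\|\mathfrak a\zeta\|_G+\|\zeta\|_G\lesssim\sqrt E.
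\end{equation}
The powers of $\lambda$ cancel in the product $|\bar\zeta'|\,\|\Xi\|_G$.

\emph{The energy identity.} Let $\Phi$ be the harmonic extension of $\varphi$, with Neumann condition on the bottom. The domain is transported by the divergence-free field $u$, so
\[
\frac12\frac d{dt}\|\varphi\|_G^2=\int G\varphi\,D_t\varphi\,dx-\int_\Omega\nabla\Phi\cdot(\nabla u)\nabla\Phi.
\]
By \eqref{p-eq}--\eqref{corr}, the right-hand side equals
\[
\int G\varphi\,(\gamma\zeta_x)_x+O\bigl(E/t+t^{-C}\|f\|_3\sqrt E\bigr).
\]
Differentiating \eqref{z-eq} gives
\[
D_t\zeta_x=(G\varphi)_x-2V_x\zeta_x-V_{xx}\zeta^\circ-\bar\zeta\,(V-V^\flat)_{xx}+\partial_xf_1.
\]
By \eqref{hardy} and Lemma~\ref{coef}, the three middle terms are $O(\sqrt E/t)$ in $L^2$. Hence $\frac12\frac d{dt}\int\gamma\zeta_x^2$ equals $\int\gamma\zeta_x(G\varphi)_x$ up to the same error as above. The two principal terms cancel. For $\int\zeta^2$, use \eqref{z-eq} and $|\int\zeta G\varphi|\le\|\zeta\|_G\|\varphi\|_G$. We arrive at
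\[
E'\le\frac CtE+t^{-C}\|f\|_3\sqrt E.
\]
The Gr\"onwall factor on $[\epsilon',\bar t\,]$ is at most $(\epsilon')^{-C}$. Finally, the trace inequality in the flattened strip gives $\|\varphi_x\|_{H^{-1/2}}\le t^{-C}\|\varphi\|_G$. Thus $\|\dot U\|_1\le t^{-C}\sqrt E$, and the proposition follows.
\end{proof}

\section{Propagation of higher regularity}\label{sec-high}
We prove Proposition~\ref{high}. The arclength formulation follows \cite{HLS,Ambrose}, and the use of a curvature energy follows Shatah--Zeng~\cite{SZ}. Only the interval $[\epsilon,\bar t\,]$, where $U=U^\epsilon$ is an exact solution, needs attention. The letter $K$ denotes any bound of the form $\epsilon^{-C}$, where $C$ may depend on the order of differentiation. Implicit constants are independent of $\epsilon$.

Parametrize the surface by $z(t,\alpha)\in\mathbb C$, with
\[
z_\alpha=\ell(t)e^{i\theta},\qquad z(\alpha+2\pi)=z(\alpha)+2\pi,\qquad \operatorname{Re}z(0)=0.
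\]
Lemma~\ref{coef} gives $\ell\asymp1$ and $\cos\theta\gtrsim1$. Put $\partial_s=\ell^{-1}\partial_\alpha$ and $\Lambda=|\partial_s|$, so that $\kappa=\theta_s$. Sobolev norms in this section refer to $\alpha\in\T$. Let $\PP$ be the projection onto positive frequencies. Let $\mathcal H$ be the Hilbert transform, normalized by $\mathcal H\partial_s=\Lambda$.

\subsection{Holomorphic traces}
\begin{lemma}\label{hol}
Let $a\ge2$ and $\|\theta\|_{H^{a-1/2}}\le K$. Let $f$ be the surface trace of a holomorphic function on $\Omega$ that is smooth up to the boundary and real on the bottom. If $\|f\|_{H^1}\le K$, then, for every $c\in H^a$,
\[
\|\PP(cf)\|_{H^a}\lesssim\|f\|_\infty\|c\|_{H^a}+K\|c\|_\infty.
\]
\end{lemma}
\begin{proof}
Reflect the function in the bottom, and apply the Plemelj formula in one period of $\{|y|<h\}$. After subtracting the flat kernel and integrating by parts, we obtain
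\[
(f+i\mathcal Hf)(\alpha)=\frac1{\pi i}\int_\T\log J(\alpha,\beta)\,f_\beta\,d\beta
+\frac1{2\pi i}\int_\T\cot\frac{\bar z(\beta)-z(\alpha)}2\,\bar z_\beta\,\bar f\,d\beta,
\]
where
\[
J=\frac{\sin\frac{z(\beta)-z(\alpha)}2}{\sin\frac{\beta-\alpha}2}
=\frac{e^{iz(\beta)}-e^{iz(\alpha)}}{e^{i\beta}-e^{i\alpha}}\,
e^{-i(z(\alpha)-\alpha+z(\beta)-\beta)/2}.
\]
Since the surface is a graph of bounded slope, $1\lesssim\operatorname{Re}J\le|J|\lesssim1$.

The divided difference in this formula sends $e^{ij\alpha}$ to a sum of $|j|$ distinct characters of $\T^2$, with frequencies $O(|j|)$. Different $j$ give disjoint sets of characters. It is therefore bounded from $H^{a+1/2}(\T)$ to $H^a(\T^2)$. The usual product and composition estimates now give $\|\log J\|_{H^a(\T^2)}\le K$.

In the second integral, $\operatorname{Im}(z(\alpha)-\bar z(\beta))\ge2\min h\gtrsim\epsilon^k$. The kernel is thus bounded by $K$ in $H^a_\alpha$, uniformly in $\beta$. Since $f+i\mathcal Hf$ is $2\PP f$ plus the mean of $f$, we get $\|\PP f\|_{H^a}\le K$.

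Finally, Bony's paraproduct $T_c$ commutes with $\PP$. It satisfies
\[
\|T_c\PP f\|_{H^a}\lesssim\|c\|_\infty\|\PP f\|_{H^a},\qquad
\|cf-T_cf\|_{H^a}\lesssim\|f\|_\infty\|c\|_{H^a},
\]
which proves the lemma.
\end{proof}

For real functions $f_1,f_2$, we will combine this lemma with
\begin{equation}\label{realpair}
\|f_2-\mathcal Hf_1\|_{H^a}\lesssim\|\PP(f_1-if_2)\|_{H^a}+\|f_2\|_{L^2}.
\end{equation}

\subsection{The curvature energy}
\emph{Equations on the surface.} Identify $u$ with $u_1+iu_2$. Then $F=\bar u$ is holomorphic and real on the bottom, as are $F_z$ and $F_t$. Define real functions $\sigma,\omega$ by $u_s=(\sigma+i\omega)e^{i\theta}$. Let $p$ be the pressure plus $gy$, so that $p=-\kappa+gy$ on the surface. With $p_n$ its outward normal derivative, the chain rule and Euler's equation give
\begin{equation}\label{traces}
\sigma-i\omega=e^{2i\theta}F_z,\qquad p_s-ip_n=-e^{i\theta}(F_t+uF_z).
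\end{equation}
By Lemma~\ref{coef}, $|\sigma|+|\omega|+|F_z|\lesssim1/t$.

The material derivative satisfies $[D_t,\partial_s]=-\sigma\partial_s$ and $D_t\theta=\omega$. Differentiating $D_tu=-\nabla p$ along the surface, we obtain
\begin{equation}\label{geom}
D_t\kappa=\omega_s-\kappa\sigma,\qquad
D_t\sigma=-p_{ss}+\kappa p_n-\sigma^2+\omega^2.
\end{equation}
In the variable $\alpha$, we have $D_t=\partial_t+b\partial_\alpha$, where $b_\alpha=\sigma-\ell'/\ell$ and $b(t,0)=0$. The quotient $\ell'/\ell$ is the mean of $\sigma$. Hence $\|b_\alpha\|_\infty+|\ell'|\lesssim1/t$.

\emph{The induction.} For $m\in\frac12\mathbb N$ with $m\ge3$, put
\[
X_m=\|\kappa\|_{H^{m+1/2}}+\|\sigma\|_{H^m}.
\]
Trapping, Lemma~\ref{poly} and the chain rule bound $X_3$, and the $H^1$ norms of the traces of $F,F_z,F_t$, by $K$. At $t=\epsilon$, they bound every $X_m$ by $K$. We assume $X_m\le K$ on $[\epsilon,\bar t\,]$ and prove the same for $X:=X_{m+1/2}$.

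The hypothesis gives $\|\theta\|_{H^{m+3/2}}+\|b\|_{H^{m+1}}\le K$, so Lemma~\ref{hol} applies for $2\le a\le m+2$. From \eqref{realpair} and the first identity in \eqref{traces},
\[
\|\omega-\mathcal H\sigma\|_{H^{m+1/2}}\le K,\qquad
\|\omega-\mathcal H\sigma\|_{H^{m+2}}\lesssim X/t+K.
\]
In particular, $\|\omega\|_{H^m}+\|u\|_{H^{m+1}}\le K$ and $\|\omega\|_{H^{m+1/2}}\lesssim X+K$. Applying the lemma to the second identity, with $c=e^{i\theta}$ and $c=e^{i\theta}u$, gives
\[
\|p_n+\Lambda\kappa\|_{H^{m+1/2}}\le K.
\]
Thus \eqref{geom} becomes
\begin{equation}\label{system}
D_t\kappa=(\Lambda-\kappa)\sigma+R_1,\qquad
D_t\sigma=-(\Lambda+\kappa)\Lambda\kappa+R_2,
\end{equation}
where
\[
R_1=\omega_s-\Lambda\sigma,\qquad
R_2=\kappa(p_n+\Lambda\kappa)-g\kappa\cos\theta-\sigma^2+\omega^2.
\]
The preceding bounds and the tame product estimate give
\[
\|R_1\|_{H^{m+1}}+\|R_2\|_{H^{m+1/2}}\lesssim X/t+K,\qquad \|R_2\|_{H^m}\le K.
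\]

\emph{Cancellation of the subprincipal terms.} Set $\mu=(\Lambda-\kappa)\sigma$. Since $(\Lambda-\kappa)(\Lambda+\kappa)=\Lambda^2+[\Lambda,\kappa]-\kappa^2$, system \eqref{system} gives
\[
D_t\kappa=\mu+R_1,\qquad D_t\mu=-\Lambda^3\kappa+R_3,
\]
with
\[
R_3=[D_t,\Lambda]\sigma-[\Lambda,\kappa]\Lambda\kappa+\kappa^2\Lambda\kappa+(\Lambda-\kappa)R_2-\sigma(\omega_s-\kappa\sigma).
\]
We use the Kato--Ponce estimate~\cite{KP}: for $a\ge1$,
\begin{equation}\label{KP}
\|[\Lambda^a,c]f\|_{L^2}\lesssim\|c_\alpha\|_\infty\|f\|_{H^{a-1}}+\|c\|_{H^a}\|f\|_\infty.
\end{equation}
Writing $\Lambda^a[\Lambda,c]=[\Lambda^{a+1},c]-[\Lambda^a,c]\Lambda$, we deduce
\[
\|[\Lambda,c]f\|_{H^a}\lesssim\|c_\alpha\|_\infty\|f\|_{H^a}+\|c\|_{H^{a+1}}\|f\|_{H^2}.
\]
Take $a=m-1/2$. The second and third terms of $R_3$ are then bounded by $K$ in $H^a$, and each of the others by $CX/t+K$.

Now define
\[
E_m=\|\Lambda^{m+1}\kappa\|_{L^2}^2+\|\Lambda^{m-1/2}\mu\|_{L^2}^2,
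\]
so that $X\lesssim\sqrt{E_m}+K$ and $E_m(\epsilon)\le K$. In $E_m'$, the contributions of $\mu$ and $-\Lambda^3\kappa$ cancel. The transport terms are controlled by \eqref{KP} and an integration by parts. Consequently
\[
E_m'\lesssim\frac{E_m}t+K\sqrt{E_m}.
\]
The Gr\"onwall factor is a fixed power of $\epsilon^{-1}$, so $E_m\le K$ and $X\le K$. This completes the induction.

Every Sobolev norm of $\theta$ and of the trace of $u$ is therefore bounded by some $K$. Since $\partial_\alpha\operatorname{Re}z\gtrsim1$, $h_x=\tan\theta$ and $w=u_1+h_xu_2$, the chain rule gives $\|U\|_s\le\epsilon^{-C_s}$ for every $s$. This proves Proposition~\ref{high}. \qed

\end{document}
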